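\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\hn}{\widehat{\mathfrak n}}
\newcommand{\Q}{\mathfrak Q}
\newcommand{\disj}{\mathrm{disj}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}
\title[Gauge algebras and instantons]{Unstable cohomology of gauge algebras in two variables and instanton moduli spaces}
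\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the continuous cohomology of the formal gauge algebra of a surface in all degrees and for every simple Lie algebra. After passing to the universal central extension, it is the limit of the coherent cohomology of Uhlenbeck spaces of bundles on the projective plane. We deduce that the formula suggested by the Loday--Quillen--Tsygan theorem, which is false at finite rank, becomes exact once a correction is added for each instanton number $j$. This correction is built from the coordinate ring of the $j$-instanton moduli space and begins in degree $2jh$, where $h$ is the dual Coxeter number. Taking Euler characteristics gives a two-variable Macdonald identity involving Nekrasov's partition function.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A gauge algebra is the Lie algebra of sections of a Lie algebra bundle. For a simple fibre $\g$, its second continuous cohomology was found by Maier \cite{Ma} and by Janssens and Wockel \cite{JW}. To reach higher degrees, Miaskiwskyi \cite{Mi} proved a topological Loday--Quillen--Tsygan theorem, which applies to the fibre $\mathfrak{gl}_n$ in degrees that are small compared with $n$. He singles out the unstable local cohomology, unknown even in the algebraic setting, as an obstacle to going further.

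The local problem concerns $\g\otimes\C[x_1,\dots,x_d]$. For $d=1$ it was solved by Garland and Lepowsky \cite{GL}, whose theorem has Macdonald's identities as its Euler characteristic. Feigin and Loday suggested that the cohomology of a general current algebra is freely generated by classes from cyclic homology, see \cite[10.3.9]{Lo}. This holds for truncated polynomials in one variable \cite{FGT} and fails in general \cite{Te2}. For $d=2$, the part of the relative cohomology whose degree equals its polynomial weight is the subject of a conjecture of Cachazo, Douglas, Seiberg and Witten \cite{CDSW}; see \cite{Ku,CF} for its resolution. We know of no earlier description of the whole cohomology, even for $\mathfrak{sl}_2$.

We give such a description for $d=2$ and all simple $\g$. Let $G$ be the simply connected group, $h$ the dual Coxeter number, and $\hg=\g\ltimes\hn$ the universal central extension of $\g\otimes\C[x,y]$. Theorem~\ref{thm:A} is an isomorphism of algebras
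\[
H^\bullet(\hn)\cong\varprojlim_k H^\bullet(Y_k,\OO),
\]
where $Y_k$ is an Uhlenbeck space of $G$-bundles on $\PP^2$ with instanton number $k$, framed at a point.

The Feigin--Loday formula would say that $H^\bullet(\hg,\g)=H^\bullet(\hn)^G$ equals $\C$. Theorem~\ref{thm:B} replaces it by a true statement. If $R_j$ is the coordinate ring of the space of framed instantons of charge $j$, then two successive spectral sequences give
\[
\bigoplus_{j\ge0}\Big(\big(R_j\cdot(dx\wedge dy)^{jh}\big)^*\otimes H^{\bullet-2jh}(\hn)\Big)^G\ \Longrightarrow\ \C .
\]
The summand $j=0$ is $H^\bullet(\hg,\g)$. So every unstable class is cancelled by instantons concentrated at the origin. The Euler characteristic of this statement is a constant term identity for every simple group (Corollary~\ref{cor:id}).

Several ideas are borrowed. The spaces and their factorization property come from Braverman, Finkelberg and Gaitsgory \cite{BFG}. Rational singularities and large-degree limits of the analogous spaces for finite-dimensional flag varieties are studied in \cite{BF}. Teleman \cite{Te1} related current algebras on curves to the coherent cohomology of moduli stacks. The link between instantons and relations among cocycles originates in physics \cite{CDSW}. Integral equations of a different kind for instanton partition functions of classical groups were proposed in \cite{GK}.

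Sections~\ref{sec:lie} and~\ref{sec:inst} introduce the Lie algebras and the moduli spaces. Section~\ref{sec:main} contains the two theorems and their consequences, and Section~\ref{sec:comments} discusses their limits. Theorem~\ref{thm:A} is proved in Section~\ref{sec:proof}. The appendices compute $R_k$ in a stable range and prove a codimension estimate.

\section{Current algebras in two variables}\label{sec:lie}

\subsection{Preliminaries and definitions}
We work over $\C$. Put $A=\C[x,y]$ and $\mathfrak m=(x,y)$, and write $\Omega^i$ for polynomial $i$-forms. Thus $\Omega^2\cong\Omega^1/dA$ is the first cyclic homology of $A$.

\begin{definition}
Let $\hg=(\g\otimes A)\oplus\Omega^2$, with $\Omega^2$ central and
\[
[\xi\otimes f,\eta\otimes f']=[\xi,\eta]\otimes ff'+(\xi,\eta)\,df\wedge df' .
\]
Put $\n=\g\otimes\mathfrak m$ and $\hn=\n\oplus\Omega^2\subset\hg$.
\end{definition}

The group $G\times GL_2$ acts on these algebras. We call the grading by the centre of $GL_2$ the \emph{weight}, normalized so that the functions $x,y$ have weight $-1$. Cochains then have nonnegative weights. Duals and inverse limits are always taken weight by weight, so our cohomology is the continuous cohomology of the $\mathfrak m$-adic completions. We have
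\[
H^\bullet(\hg)=H^\bullet(\g)\otimes H^\bullet(\hg,\g),\qquad H^\bullet(\hg,\g)=H^\bullet(\hn)^G .
\]
By Kassel's theorem \cite{Ka}, $\hg$ is the universal central extension of $\g\otimes A$. In particular its cocycle gives an isomorphism
\begin{equation}\label{eq:kassel}
(\Omega^2)^*\cong H^2(\n)^G .
\end{equation}

\subsection{Relation to gauge algebras}
Let $\mathcal K$ be a Lie algebra bundle with fibre $\g$ on a manifold $M$ of dimension at least two. Let $\widehat\Gamma_c(\mathcal K)$ be the central extension of $\Gamma_c(\mathcal K)$ by $\Omega^1_c(M)/dC_c^\infty(M)$ with cocycle $(\xi,\nabla\eta)$, for a Lie connection $\nabla$ \cite{JW}.

\begin{lemma}\label{lem:gauge}
The algebra $H^\bullet(\hg,\g)$ embeds in the continuous cohomology of $\widehat\Gamma_c(\mathcal K)$.
\end{lemma}

\begin{proof}
Trivialize $\mathcal K$ on a chart and take $\nabla$ trivial there. Taylor expansion along a coordinate plane maps $\widehat\Gamma_c(\mathcal K)$ to the completion of $\hg$. Substituting compactly supported cut-offs of the two coordinates for $x,y$ maps $\hn$ to $\widehat\Gamma_c(\mathcal K)$. The composite is the inclusion of $\hn$, and $H^\bullet(\hg,\g)\to H^\bullet(\hn)$ is injective.
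\end{proof}

\section{Instanton moduli spaces}\label{sec:inst}

\subsection{Preliminaries and definitions}
For $o\in\PP^2$, let $\check o\subset\check\PP^2$ be the pencil of lines through $o$. Suppose a $G$-bundle $F$ with instanton number $k$ is trivial on some line. The lines on which it is nontrivial, its \emph{jumping lines}, form a curve $\tau(F)\subset\check\PP^2$ of degree $k$. This curve is the pullback of the divisor of nontrivial bundles in $\mathrm{Bun}_G(\PP^1)$.

Suppose $F_1,F_2$ are framed at $o$ and no line through $o$ jumps for both. On the blow-up of $o$, each is canonically trivialized over its non-jumping lines. Gluing along these trivializations gives a bundle $F_1\#F_2$ on $\PP^2$, framed at $o$.

Fix a line $\ell$ and affine coordinates $(a,b)$ on its complement $\A^2$. Let $M_k=M_k(\ell)$ be the moduli space of bundles with instanton number $k$ trivialized on $\ell$. These are the same as bundles on $\PP^1\times\PP^1$ trivialized on the two lines at infinity. Let $\mathbb O\subset\g$ be the minimal nilpotent orbit. Its closure is normal, with coordinate ring $\bigoplus_mV_{m\theta}^*$, where $\theta$ is the highest root.

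We use the following facts from \cite[\S\S3--7]{BFG}; see also \cite[\S2]{BFN} and \cite{Na2}.

\begin{theorem}\label{thm:BFG}\
\begin{itemize}
\item[i)] $M_k$ is smooth and irreducible of dimension $2kh$. It has a $G$-invariant symplectic form which transforms under $GL_2$ like $da\wedge db$.
\item[ii)] $M_k$ is open and dense in an affine variety $\overline M_k$ whose points are the pairs $(F,Z)\in M_{k-l}\times\Sym^l\A^2$, $0\le l\le k$. Addition of cycles $\overline M_k\times\Sym^l\A^2\to\overline M_{k+l}$ is a finite morphism.
\item[iii)] (Factorization.) Let $o\in\ell$, with coordinates chosen so that its pencil is $a=\mathrm{const}$. Then $\varpi(F,Z)=\tau(F)|_{\check o}+a(Z)$ is a morphism to $\Sym^k\A^1$. Over pairs of disjoint divisors, the map $(F_1\#F_2,Z_1+Z_2)$ identifies $(\overline M_k\times\overline M_l)_{\disj}$ with the base change of $\overline M_{k+l}$ along addition of divisors.
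\item[iv)] $\overline M_1=\A^2\times\overline{\mathbb O}$. For $z=(a_1,b_1)$ and $\xi\in\mathbb O$, the bundle $F_{z,\xi}$ is glued from trivial bundles on $\{a\ne a_1\}$ and $\{b\ne b_1\}$ by
\begin{equation}\label{eq:one}
\exp\frac{\xi}{(a-a_1)(b-b_1)} .
\end{equation}
\end{itemize}
\end{theorem}

By \eqref{eq:one}, the $F_{z,s\xi}$ form a bundle on $(\PP^2\setminus z)\times\A^1_s$ which is trivial at $s=0$.

\begin{definition}
Put $R_k=\OO(M_k)$ and $U_k=U_k(\ell)=\operatorname{Spec}R_k$.
\end{definition}

The boundary of $M_k$ has codimension $2h-2\ge2$, so $U_k$ is the normalization of $\overline M_k$. Normalization commutes with \'etale base change, so $U_k$ also factorizes.

Factorization lifts the addition of a point to the normalizations over a dense open set, and the lift extends everywhere by finiteness. It is the only lift, because normalization is injective over a general point $(F,z)$. Hence it is independent of $o$. Iterating gives finite maps $U_k\times\Sym^l\A^2\to U_{k+l}$ compatible with factorization.

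Scaling $a$ and $b$ gives $R_k$ a bigrading. The functions $a_1,b_1,\xi$ on $U_1$ have bidegrees $(1,0)$, $(0,1)$, $(1,1)$.

\begin{lemma}\label{lem:U}\
\begin{itemize}
\item[i)] All bidegrees in $R_k$ are nonnegative. The part of $b$-degree zero is $\OO(\Sym^k\A^1)$, and each part of fixed $b$-degree is finite over it. So $U_k$ is a cone with vertex $v=k\cdot0$.
\item[ii)] $U_k$ is Gorenstein. Its local cohomology at $v$ lies in degree $2kh$ and equals
\[
N_k:=\big(R_k\cdot(da\wedge db)^{kh}\big)^* .
\]
\end{itemize}
\end{lemma}

\begin{proof}
i) The ring $R_k$ embeds in $\OO((U_1^k)_{\disj})$, where $b$-degrees are nonnegative. An element of $b$-degree zero is a rational function of $\varpi$. It is a regular function of $\varpi$, since the cycles on $b=0$ give a section of $\varpi$. Finiteness follows from finite generation of $R_k$. The roles of $a$ and $b$ are symmetric.

ii) If $h\ge3$, the singular locus has codimension at least four, so the symplectic form extends to any resolution \cite{Fl}. For $SL_2$, framed torsion-free sheaves give a symplectic resolution \cite{Na1}. Thus $U_k$ has symplectic singularities, which are rational and Gorenstein \cite[Prop.~1.3]{Be}. The top power of the symplectic form generates the canonical module. Now apply graded local duality.
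\end{proof}

\subsection{Removing the framing}
Let $\Pi_k$ be the projective space of curves of degree $k$ in $\check\PP^2$. The curves avoiding $\ell$ form an affine open subset, so $\tau$ extends to $U_k(\ell)$. By Theorem~\ref{thm:BFG}~iii), it takes a point over $(F,\sum z_i)$ to $\tau(F)+\sum\check z_i$.

If a bundle is trivial on $\ell$ and $\ell'$, evaluation at $\ell\cap\ell'$ matches their framings. Passing to rings of functions, this identifies the open subsets of $U_k(\ell)$ and $U_k(\ell')$ on which $\tau$ avoids both lines. For three lines, the identifications compose to the action of the holonomy around the triangle. The holonomy is a $G$-valued regular function on an open subset of $M_k(\ell)$. It extends over the boundary because $G$ is affine, and the cocycle identities persist by density.

\begin{definition}
Let $\Q_k$ be the stack glued in this way from the $[U_k(\ell)/G]$, and $\tau\colon\Q_k\to\Pi_k$ the resulting morphism. For $o\in\PP^2$, let $Y_k(o)$ be the scheme glued from the $U_k(\ell)$ with $o\in\ell$.
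\end{definition}

The stack $\Q_k$ is Cohen--Macaulay and carries an action of $PGL_3$. The scheme $Y_k(o)$ is the $G$-torsor of framings at $o$ over the open substack where $\check o\not\subset\tau$. It is affine over $\Sym^k\check o$ and factorizes over it, equivariantly for the stabilizer of $o$.

\begin{lemma}\label{lem:add}
The addition maps glue to a finite morphism $\Q_k\times\Sym^l\PP^2\to\Q_{k+l}$.
\end{lemma}

\begin{proof}
It suffices to treat $l=1$ and a general pair $(F,z)$. Let $o=\ell\cap\ell'$. The $G$-fixed points of $Y_1(o)$ form a copy of $\PP^2\setminus o$. In both charts, addition is factorization of $Y_{k+1}(o)$ applied to $F$ and the fixed point $z$. So the two maps agree.

The sum is the limit of $F\#F_{z,s\xi}$ as $s\to0$. Away from $z$, these bundles form a family which specializes to $F$. Their holonomies around a triangle avoiding $z$ therefore tend to that of $F$. This is the compatibility on triple overlaps.
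\end{proof}

\section{The cohomology in all degrees}\label{sec:main}

\subsection{A geometric model}
Write $\PP^2=\operatorname{Spec}A\cup\ell_\infty$, with origin $0$, and identify the pencil $E=\check0$ with $\ell_\infty$. We form $N_j$ using the line $\ell_\infty$ and the coordinates $x,y$. Its weight spaces $N_{j,r}$ are finite-dimensional and vanish for $r<2jh$.

Put $Y_k=Y_k(0)$ and $D_k=\Sym^kE\cong\PP^k$. Off the line $x=0$ we use the coordinates $a=y/x$ and $b=1/x$, in which weight is $b$-degree. By Lemma~\ref{lem:U}, the direct image of $\OO_{Y_k}$ on $D_k$ has nonnegative weights. It is coherent in each weight and equals $\OO_{D_k}$ in weight zero. So $H^\bullet(Y_k,\OO)$ is finite-dimensional in each weight and equals $\C$ in weight zero.

Adding a point of $\ell_\infty$ gives a map $Y_k\times\ell_\infty\to Y_{k+1}$. Since $H^\bullet(\ell_\infty,\OO)=\C$, it makes the algebras $H^\bullet(Y_k,\OO)$ an inverse system.

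\begin{theorem}\label{thm:A}
There is a $G\times GL_2$-equivariant isomorphism of graded algebras
\[
H^\bullet(\hn)\cong\varprojlim_kH^\bullet(Y_k,\OO).
\]
\end{theorem}

The proof is in Section~\ref{sec:proof}. The next subsection does not depend on it.

\subsection{Instantons at the origin}
Let $\Q_k^j\subset\Q_k$ be the locus where $\check0$ occurs in $\tau$ with multiplicity exactly $j$. These loci stratify $\Q_k$, and the open stratum is $\Q_k^0=[Y_k/G]$. Let $T_{k,j}$ be the image of $\Q^0_{k-j}$ under addition of $j\cdot0$. It is closed in $\Q_k^j$ by Lemma~\ref{lem:add}.

\begin{proposition}\label{prop:local}
We have $T_{k,j}\cong[Y_{k-j}/G]$. The local cohomology of $\OO$ along $T_{k,j}$ is a single sheaf $\mathcal H_{k,j}$, in degree $2jh$. It has an exhaustive increasing $GL_2$-stable filtration with quotients $N_{j,r}\otimes\OO_{Y_{k-j}}$. These identifications are compatible with adding a point of $\ell_\infty$.
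\end{proposition}

\begin{proof}
For $o\in\ell_\infty$, let $\ell_o$ be the line through $0$ and $o$. The open subsets $T^o\subset T_{k,j}$ on which $\tau-j\check0$ avoids $\ell_o$ cover $T_{k,j}$. On $T^o$, the divisor $\tau|_{\check o}$ is the sum of $j[\ell_o]$ and a divisor disjoint from it.

Factorization of $Y_k(o)$ therefore identifies $T^o$ with $[U_{k-j}(\ell_o)/G]$. It also identifies an \'etale neighbourhood of $T^o$ with a neighbourhood of $\{v\}\times U_{k-j}(\ell_o)$ in $U_j(\ell_\infty)\times U_{k-j}(\ell_o)$, modulo $G$. This respects weights, because scaling fixes $o$. By Lemma~\ref{lem:U}, the local cohomology in this chart is
\[
N_j\otimes\OO(U_{k-j}(\ell_o)),\quad\text{in degree }2jh .
\]

Let $\mathcal H^{\le r}$ be the submodule generated by the elements of weight at most $r$. The maximal ideal of $v$ has negative weights, while $\OO(U_{k-j}(\ell_o))$ has nonnegative weights. Hence
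\[
\mathcal H^{\le r}=N_{j,\le r}\otimes\OO(U_{k-j}(\ell_o)).
\]
These submodules agree on overlaps. Indeed, over $T^o\cap T^{o'}$ the torsors $Y_k(o)$ and $Y_k(o')$ are isomorphic, equivariantly for scaling, by transport along $\ell_o$ and $\ell_{o'}$ in $Y_{k-j}$. This isomorphism extends equivariantly to each infinitesimal neighbourhood. The obstructions vanish because they lie in the higher cohomology of an affine scheme modulo the reductive group $G\times\C^\times$.

The quotient $\mathcal H^{\le r}/\mathcal H^{\le r-1}$ is a vector bundle on $Y_{k-j}$, locally free on generators of weight $r$. So it is the pullback of its weight $r$ part, a vector bundle $\mathcal V_r$ on $D_{k-j}$. To identify $\mathcal V_r$, pull local cohomology back along the map
\[
[U_j(\ell_\infty)/G]\times D_{k-j}\to\Q_k
\]
which adds cycles on $\ell_\infty$. This gives a globally defined equivariant map to $N_j\otimes\OO_{D_{k-j}}$. In each chart it is the identity on $N_j$ tensored with the projection of $\OO(U_{k-j}(\ell_o))$ to weight zero. Hence $\mathcal V_r\cong N_{j,r}\otimes\OO_{D_{k-j}}$.

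Finally, adding a point of $\ell_\infty$ affects only the second factor in each chart.
\end{proof}

The filtration gives a spectral sequence, finite in each weight,
\begin{equation}\label{eq:ss2}
\big(N_j\otimes H^\bullet(Y_{k-j},\OO)\big)^G\ \Longrightarrow\ H^\bullet(\mathcal H_{k,j}).
\end{equation}
The stratification gives a spectral sequence of cohomology with supports,
\begin{equation}\label{eq:ss1}
\bigoplus_jH^\bullet_{\Q_k^j}(\OO)\ \Longrightarrow\ H^\bullet(\Q_k,\OO).
\end{equation}

\begin{proposition}\label{prop:vanish}
Fix $n$. For all sufficiently large $k$ and all $i\le n$:
\begin{itemize}
\item[i)] $H^i_{\Q_k^j}(\OO)=H^{i-2jh}(\mathcal H_{k,j})$ for every $j$;
\item[ii)] $H^i(\Q_k,\OO)$ is $\C$ for $i=0$ and zero otherwise.
\end{itemize}
In particular $H^1(Y_k,\OO)^G=0$ for large $k$.
\end{proposition}

\begin{proof}
i) We may assume $j\ge1$. Let $u\in U_k(\ell)$ represent a point of $\Q_k^j$ lying over $(F,Z)$. Suppose $F$ is trivial on a general line $\ell'$ through $0$. Then $0$ has multiplicity $j$ in $Z$. Factorization at $\ell\cap\ell'$ splits off a point of $U_j$ lying over $j\cdot0$. That fibre of the normalization is finite and stable under scaling, so it consists of the vertex. Thus $u\in T_{k,j}$.

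By Proposition~\ref{prop:codim}, the remaining points of $\Q^j_k$ have codimension greater than $n$ in $\Q_k$ for large $k$. Since $\Q_k$ is Cohen--Macaulay, they carry no local cohomology in degrees at most $n$.

ii) By i), \eqref{eq:ss2} and \eqref{eq:ss1}, all weights in $H^i(\Q_k,\OO)$ are nonnegative, and the weight zero part is $H^i(D_k,\OO)$.

On the other hand, $H^i(\Q_k,\OO)=H^i(\Pi_k,\tau_*\OO)$ is a rational representation of $PGL_3$. In a finite-dimensional representation of $PGL_3$, the weights of a one-parameter subgroup sum to zero. So all the weights are zero, which proves ii).

The last assertion follows from \eqref{eq:ss1}, since the terms with $j\ge1$ begin in degree $2h\ge4$.
\end{proof}

\subsection{The instanton spectral sequence}
Define the \emph{$j$-instanton term} by
\[
I_j^\bullet=\varprojlim_kH^\bullet(\mathcal H_{k,j}).
\]

\begin{theorem}\label{thm:B}
For every simple $\g$ we have $I_0^\bullet=H^\bullet(\hg,\g)$, and there are $GL_2$-equivariant spectral sequences
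\[
\bigoplus_{j\ge0}I_j^{\bullet-2jh}\ \Longrightarrow\ \C,
\qquad\qquad
\big(N_j\otimes H^\bullet(\hn)\big)^G\ \Longrightarrow\ I_j^\bullet .
\]
In the first, the differential $d_r$ raises $j$ by $r$ and the limit lies in degree zero. In the second, the differentials lower the weight of the factor $N_j$. Both are finite in each total weight.
\end{theorem}

\begin{proof}
Adding a point of $\ell_\infty$ preserves the multiplicity of $\check0$ in $\tau$. Together with Proposition~\ref{prop:local}, this makes \eqref{eq:ss2} and \eqref{eq:ss1} inverse systems of spectral sequences. By Proposition~\ref{prop:vanish}, their terms in any fixed degree and weight are finite-dimensional for large $k$. Inverse limits of such systems are exact. Pass to the limit, and apply Proposition~\ref{prop:vanish} and Theorem~\ref{thm:A}.
\end{proof}

\subsection{Applications}
Let $K\subset G$ be a maximal compact subgroup, with Haar probability measure $du$. Let $Z_j(u;p,q)$ be the character of $R_j$, where $x,y$ have eigenvalues $p,q$. The generating series of the $Z_j$ is the $K$-theoretic Nekrasov partition function of pure gauge theory; see \cite{NY} for type $A$.

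\begin{corollary}\label{cor:id}
For every simple $G$, the following identity holds in $\mathbb Z[[p,q]]$:
\[
\int_K\ \prod_{\substack{m,n\ge0\\m+n>0}}\det\big(1-p^mq^n\Ad u\big)\ \sum_{j\ge0}(pq)^{jh}Z_j(u;p,q)\,du
=\prod_{m,n\ge1}\frac1{1-p^mq^n}.
\]
\end{corollary}

\begin{proof}
The Euler characteristic of the chain complex of $\hn$ is the product of determinants times $\prod_{m,n\ge1}(1-p^mq^n)$, the latter factor coming from $\Omega^2$. The character of $N_j^*$ is $(pq)^{jh}Z_j$. Take Euler characteristics in the dual of Theorem~\ref{thm:B}.
\end{proof}

\begin{example}
At $p=0$ this is the constant term of Macdonald's identity for the affine root system of $\g$. For $SL_2$, the coefficient of $p^2$ reads
\[
\Big(\frac q{1-q}+\frac{q^4}{(1-q)(1-q^2)}\Big)+\frac{q^2}{1-q}=\frac q{1-q}+\frac{q^2}{(1-q)(1-q^2)} .
\]
The bracket is the term $j=0$, and the next summand is the term $j=1$.
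\end{example}

\begin{corollary}\label{cor:low}
For $0<i\le4h-3$ we have $H^i(\hg,\g)\cong I_1^{\,i+1-2h}$. In particular, this group vanishes for $0<i<2h-1$, and, with tensor products over $A$,
\[
H^{2h-1}(\hg,\g)\cong\big((\Omega^2)^{\otimes h}\big)^*,\qquad
H^{2h}(\hg,\g)\cong\big(\Omega^1\otimes(\Omega^2)^{\otimes(h+1)}\big)^* .
\]
\end{corollary}

\begin{proof}
The terms with $j\ge2$ begin in degree $4h$, which gives the first two claims. We have $R_1=A\otimes\bigoplus_mV_{m\theta}^*\,(dx\wedge dy)^m$ and $H^1(\hn)=(\g\otimes\mathfrak m/\mathfrak m^2)^*$. So the two displayed duals are the terms of degrees $0$ and $1$ in $(N_1\otimes H^\bullet(\hn))^G$. Their lowest weights are $2h$ and $2h+3$. The term of degree $2$ has weights at least $2h+4$, since $H^2(\hn)^G=0$.

Polynomial vector fields act on $H^\bullet(\hg,\g)$. The dual of a module of tensor fields of irreducible type is induced from its lowest weight space. It is irreducible unless the fields are differential forms \cite{Ru}. So if the lowest weight space of one of our two terms survives, it generates a submodule with the character of the whole term, and the whole term survives.

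In degree $0$ the lowest weight space survives for reasons of weight. Hence no differential leaves degree $0$, and the same reasoning then applies in degree $1$.
\end{proof}

\section{Comments and further outlook}\label{sec:comments}

Theorem~\ref{thm:A} identifies the cohomology geometrically, and Theorem~\ref{thm:B} resolves its invariant part by cohomology of lower degree and weight. They do not give a closed formula for all Betti numbers. For that, one would need the other isotypic components of $H^\bullet(\hn)$ and the differentials.

Let $S\in H^2(\g\otimes A,\g)$ be the class dual to $dx\wedge dy$. The relation $S^h=0$ of \cite{CDSW,CF} has weight $2h$. After the central extension it produces a class of degree $2h-1$, the lowest one in Corollary~\ref{cor:low}. Our class $1\in R_1$ thus accounts for the relation which physicists deform by a one-instanton effect.

The results are local. By Lemma~\ref{lem:gauge}, the classes found here are nonzero for the extended gauge algebra of every manifold of dimension at least two. We have not carried out the local-to-global step considered in \cite{Mi}. The method also depends on dimension two, where bundles degenerate at isolated points.

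\section{Proof of Theorem~\ref{thm:A}}\label{sec:proof}

We construct a torsor over $Y_k$ under the pro-unipotent group $G_+$ of $\n$, and show that in the limit its cohomology is that of the point instantons alone. The infinite products below are graded, and only finitely many factors matter in a given weight.

\subsection{Restriction to the exceptional curve}
Regard $E$ as the exceptional curve in the blow-up of $0$. For $\Delta\in D_k$, define sheaves of groups on $E$ by
\[
\mathcal G=\exp\prod_{m\ge1}\g\otimes\OO_E(m),\qquad
\mathcal G_\Delta=\exp\prod_{m\ge1}\g\otimes\OO_E(m)(m\Delta).
\]
The first consists of the automorphisms of the trivial bundle on the formal neighbourhood of $E$ that are trivial on $E$. Its group of global sections is $G_+$.

Let $\mathbb V_k$ and $\Gr_k$ be the schemes over $D_k$ with fibres
\[
\mathcal G_\Delta(E)\qquad\text{and}\qquad\mathcal G_\Delta(\widehat\OO_\Delta)/\mathcal G(\widehat\OO_\Delta).
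\]
The second factorizes over disjoint divisors. The universal divisor has class $\OO_{D_k}(1)\boxtimes\OO_E(k)$. So the logarithm identifies $\mathbb V_k$ with a vector bundle, and the weight $m$ part of $\mathbb V_k^*$ is a sum of copies of $\OO_{D_k}(-m)$.

In the chart $(a,b)$, let $P(a)$ be the monic equation of $\Delta$. The Lie algebra of $\mathcal G_\Delta(E)$ is the direct sum of that of $G_+$ and the subalgebra of series
\begin{equation}\label{eq:g}
\log g=\sum_{m\ge1}g_m(a)\,b^{-m}=\sum_{i,j\ge0}\mu_{ij}\,a^{-i-1}b^{-j-1},\qquad P^mg_m\in\g[a].
\end{equation}
By partial fractions, these $g$ represent each point of $\Gr_k$ exactly once. Hence $\mathbb V_k\to\Gr_k$ is a $G_+$-torsor, and in this chart
\begin{equation}\label{eq:Gr}
\OO(\Gr_k)=\OO(\Sym^k\A^1)\big[\mu_{ij}:i<(j+1)k\big],
\end{equation}
where $\mu_{ij}$ stands for its components in a basis of $\g$.

A bundle in $Y_k$ restricts to a $\mathcal G$-torsor on $E$ with a trivialization off its jumping divisor $\Delta$. For reduced $\Delta$, formula \eqref{eq:one} shows that this datum lies in $\Gr_k$. The bound on poles is a closed condition, so it holds for all bundles. As $\Gr_k$ is affine over $D_k$, we obtain a morphism $Y_k\to\Gr_k$.

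This morphism respects factorization by construction. It sends a point instanton to the unit by \eqref{eq:one}, so it also respects addition of points. Put
\[
\widetilde Y_k=Y_k\times_{\Gr_k}\mathbb V_k,\qquad X_k=\Sym^k(\PP^2\setminus0).
\]
Adding cycles to the trivial bundle maps $X_k$ into the fibre of $\widetilde Y_k$ over the zero section of $\mathbb V_k$.

\subsection{The cohomology of the torsor}
\begin{proposition}\label{prop:torsor}
Restriction to $X_k$ gives
\[
\varprojlim H^\bullet(\widetilde Y_k,\OO)\cong\varprojlim H^\bullet(X_k,\OO)=\Lambda^\bullet(\Omega^2)^* .
\]
\end{proposition}

\begin{proof}
The cohomology of $\OO$ on $\PP^2\setminus0$ is $\C$ in degree zero and $(\Omega^2)^*$ in degree one. The last equality follows from the K\"unneth formula.

Let $\widetilde{\mathcal A}_k$ and $\mathcal S_k$ be the direct images on $D_k$ of the structure sheaves of $\widetilde Y_k$ and $X_k$. Let $\mathcal C_k=\widetilde{\mathcal A}_k\otimes\Lambda^\bullet\mathbb V_k^*$ be the Koszul complex of the zero section. Restriction factors as
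\[
\widetilde{\mathcal A}_k\to\mathcal C_k\to\mathcal S_k .
\]
Fix a weight, so that all three are bounded complexes of coherent sheaves.

For each of these sequences $\mathcal F_k$, adding cycles on $\ell_\infty$ gives transitive maps $\mathrm{add}^*\mathcal F_{k+l}\to\mathcal F_k\boxtimes\OO$ on $D_k\times D_l$. They induce the transition maps
\begin{equation}\label{eq:trans}
H^\bullet(D_{k+l},\mathcal F_{k+l})\to H^\bullet(D_k\times D_l,\mathcal F_k\boxtimes\OO)=H^\bullet(D_k,\mathcal F_k).
\end{equation}
The last identification can be computed by restricting to the graph of any morphism $D_k\to D_l$. All groups are finite-dimensional, so passing to the limit preserves long exact sequences.

\emph{Step 1: $\widetilde{\mathcal A}_k\to\mathcal C_k$ is an isomorphism on limit cohomology.} This is a coherent form of the contractibility of spaces of rational maps \cite{Ga}. Take $\mathcal F_k=\widetilde{\mathcal A}_k\otimes\Lambda^i\mathbb V_k^*$ with $i>0$, and $l=1$. Then \eqref{eq:trans} factors through the restriction of
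\[
H^\bullet\big(D_k\times E,\ (\widetilde{\mathcal A}_k\boxtimes\OO)\otimes\mathrm{add}^*\Lambda^i\mathbb V_{k+1}^*\big)
\]
to $D_k\times\{\mathrm{pt}\}$. The sheaf is a sum of exterior products with second factor $\OO_E(-m)$, $m>0$. These line bundles have no sections, so the restriction is zero by the K\"unneth formula. The terms with $i>0$ therefore vanish in the limit.

\emph{Step 2: so is $\mathcal C_k\to\mathcal S_k$.} Let $\mathcal N_k$ be its cone. Fix $k$, and let $\mathcal P_n$ be the derived pullback of $\mathcal N_{nk}$ along $\Delta\mapsto n\Delta$. These form a tower of perfect complexes on $D_k$. Using the graph of $\Delta\mapsto(n-1)\Delta$ in \eqref{eq:trans}, it suffices to show that $\mathcal P_n\to\mathcal P_1$ vanishes for large $n$.

We first show that the tower is pro-zero on each geometric fibre. Since $\mathbb V_k\to\Gr_k$ is flat, $\mathcal C_k$ computes the functions on the derived fibre of $Y_k\to\Gr_k$ over the unit section. So $\mathcal C_k$ factorizes, as does $\mathcal S_k$, compatibly with the transition maps. By factorization and translation, we need only consider the derived fibres at the divisors $n\cdot\{a=0\}$. There the map is
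\[
R_n\otimes^L_{\OO(\Gr_n)}\C\ \longrightarrow\ \OO(\Sym^n\A^2)\otimes^L_{\OO(\Sym^n\A^1)}\C .
\]
By \eqref{eq:Gr} and Proposition~\ref{prop:stable}, in any fixed bidegree and for large $n$ this is the identity map of $\C[\pi_{ij}:j\ge1]$. For fixed $n$ and weight, the cohomology of its cone is finite-dimensional, so it occupies finitely many bidegrees. The tower of cones is therefore pro-zero.

It follows that the homotopy colimit of the duals $\mathcal P_n^\vee$ has zero derived fibre at every point of the scheme $D_k$. Such a complex is zero \cite[Lemma~2.12]{Ne}. As $\mathcal P_1^\vee$ is compact, the map $\mathcal P_1^\vee\to\mathcal P_n^\vee$ vanishes for large $n$.
\end{proof}

\subsection{The central extension}
\begin{proof}[Proof of Theorem~\ref{thm:A}]
Represent $R\Gamma(Y_k,\OO)$ by $G\times GL_2$-equivariant commutative dg algebras, and let $\mathcal R$ be their homotopy limit. The compatible torsors $\widetilde Y_k$ give a map $C^\bullet(\n)\simeq R\Gamma(BG_+,\OO)\to\mathcal R$. Since $G_+$ is pro-unipotent, base change along $\mathrm{pt}\to BG_+$ gives, weight by weight,
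\[
\mathcal R\otimes^L_{C^\bullet(\n)}\C\simeq\operatorname{holim}_kR\Gamma(\widetilde Y_k,\OO).
\]
By Proposition~\ref{prop:torsor}, this fibre has cohomology $\Lambda^\bullet(\Omega^2)^*$. The group $G$ acts trivially on it, and hence so does $\n=[\g,\n]$. The Hochschild--Serre spectral sequence reads
\[
H^\bullet(\n)\otimes\Lambda^\bullet(\Omega^2)^*\ \Longrightarrow\ H^\bullet(\mathcal R)=\varprojlim H^\bullet(Y_k,\OO).
\]
Its transgression $(\Omega^2)^*\to H^2(\n)^G$ is injective, because $H^1(\mathcal R)^G=0$ by Proposition~\ref{prop:vanish}. By \eqref{eq:kassel} and a count of dimensions in each weight, it is bijective.

So the cocycles defining $\hn$ become exact in $\mathcal R$, and primitives for them restrict isomorphically onto the first cohomology of the fibre. Choose the primitives equivariantly. They extend our map to a map of dg algebras
\[
C^\bullet(\hn)=C^\bullet(\n)\otimes\Lambda^\bullet(\Omega^2)^*\to\mathcal R
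\]
which is a quasi-isomorphism after applying $\otimes^L_{C^\bullet(\n)}\C$. The augmentation ideal of $C^\bullet(\n)$ has positive weights, so induction on the weight shows that the map is itself a quasi-isomorphism.
\end{proof}

\appendix

\section{The stable coordinate ring}

We define two families of elements of $R_k$. The $n$-th power sum of the divisor cut by $\tau$ on the pencil $\alpha a+\beta b=\mathrm{const}$ is a polynomial
\[
\sum_{i+j=n}\binom ni\alpha^i\beta^j\,\pi_{ij}.
\]
Its coefficient $\pi_{ij}$ restricts to $\sum_ra_r^ib_r^j$ on $\Sym^k\A^2$. In particular $\Sym^k\A^2\to U_k$ is a closed embedding.

The second family consists of the $\mu_{ij}$ in \eqref{eq:g}. On $\PP^1\times\PP^1$, the function $g$ compares the canonical trivializations along vertical and horizontal lines. Interchanging $a$ and $b$ therefore inverts $g$. On $(U_1^k)_{\disj}$ the local singularities of $g$ are given by \eqref{eq:one}, and to first order in the $\xi_r$ their principal parts add. Hence
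\begin{equation}\label{eq:mu}
\mu_{ij}=\sum_ra_r^ib_r^j\,\xi_r+O(\xi^2).
\end{equation}

\begin{proposition}\label{prop:stable}
The map $\C[\pi_{ij}\ (i+j>0),\ \mu_{ij}\ (i,j\ge0)]\to R_k$ is bijective in any fixed bidegree for large $k$.
\end{proposition}

\begin{proof}
\emph{Step 1: leading terms have no poles.} For $f\in R_k$, let $\sigma(f)$ be the term of lowest degree in the $\xi_r$ of its pullback to $(U_1^k)_{\disj}$. This is the leading term of $f$ on the normal cone of $\Sym^k\A^2$.

Factorization trivializes that cone over the ordered configurations with distinct $a_r$, and also over those with distinct $b_r$. After changing the sign of $\xi$ in the second trivialization, \eqref{eq:mu} holds in both. The linear terms of the $\mu_{ij}$ determine the $\xi_r$, so the trivializations agree. Thus $\sigma(f)$ is regular outside codimension two in $(\A^2)^k$, and so $\sigma(f)\in(R_1^{\otimes k})^{S_k}$.

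The leading terms span a subalgebra $L_k$, stable under $G$ and translations. It is the associated graded algebra of $R_k$ for the order of vanishing along $\Sym^k\A^2$.

\emph{Step 2: $L_{k+l}\subset L_k\otimes L_l$.} Let $\rho=\prod_{r,s}(a_r-a'_s)$ be the resultant of the two groups of points. For $f\in R_{k+l}$, factorization gives $\rho^ef\in R_k\otimes R_l$ for some $e$. Hence $\rho^e\sigma(f)\in L_k\otimes L_l$.

Translate the first group by a parameter $t$ in the $a$-direction. Then $\rho$ becomes a monic polynomial in $t$ with coefficients in $L_k\otimes L_l$. Long division shows that the translate of $\sigma(f)$ lies in $(L_k\otimes L_l)[t]$. Now put $t=0$.

\emph{Step 3: passage to the limit.} Place the last point at the vertex of $U_1$. In a fixed bidegree, the algebras $(R_1^{\otimes k})^{S_k}$ stabilize under these maps. Their limit is the polynomial Hopf algebra on the primitive power sums $\sum_r\psi(z_r,\xi_r)$, with $\psi$ in the augmentation ideal of $R_1$.

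By Step 2, the $L_k$ eventually decrease in each bidegree, so they stabilize, and their limit $L$ is a Hopf subalgebra. By the Milnor--Moore theorem, $L$ is generated by the power sums that it contains. Those of degree $0$ and $1$ in $\xi$ are spanned by the leading terms of the $\pi_{ij}$ and $\mu_{ij}$. It remains to exclude power sums of degree $m\ge2$.

\emph{Step 4: a collision of two instantons.} Let $e_\theta$ be a highest root vector and $\lambda$ the dual root coordinate. If $L$ contains a nonzero power sum of degree $m$, then by $G$-stability it contains $\sum_r\phi(z_r)\lambda(\xi_r)^m$ for a polynomial $\phi\ne0$. Lift its image in $L_2$ to a weight vector $f\in R_2$ for the maximal torus of $G$. On the locus $\xi_r=s_re_\theta$, the torus weight forces $f$ to be homogeneous of degree $m$ in $s_1,s_2$. So there
\[
f=\phi(z_1)s_1^m+\phi(z_2)s_2^m .
\]
Consider the bundles with transition function
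\[
\exp\frac{(1+c(a-a_2))\,e_\theta}{(a-a_1)(a-a_2)(b-b_1)},\qquad1+c(a_1-a_2)\ne0 .
\]
They are induced from the $SL_2$-bundles obtained by Serre's construction from the ideal $((a-a_1)(a-a_2),\,b-b_1)$, modulo which the numerator is a unit. So they form a family in $M_2$, including along $a_1=a_2$.

For $a_1\ne a_2$, partial fractions give $s_1=(a_1-a_2)^{-1}+c$ and $s_2=-(a_1-a_2)^{-1}$. Hence
\[
\partial_cf\big|_{c=0}=m\,\phi(a_1,b_1)\,(a_1-a_2)^{1-m}
\]
is regular along $a_1=a_2$. This is impossible for $m\ge2$.
\end{proof}

\section{A codimension estimate}

We use one further result of \cite[\S15]{BFG}. On the spaces of framed bundles with a Borel reduction along $b=0$, standard at infinity, the map to coloured divisors is flat. Its component at the affine simple root is $\varpi$.

Every framed bundle admits such a reduction. As $M_k$ is smooth, an irreducible subvariety $W\subset M_k$ of codimension $c$ is thus dominated by a subvariety of codimension at most $c$ in one of these spaces. By flatness,
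\begin{equation}\label{eq:flat}
\operatorname{codim}\overline{\varpi(W)}\le c .
\end{equation}

The next lemma is a framed analogue of Donaldson's generic smoothness estimate \cite{Do}.

\begin{lemma}\label{lem:W}
For fixed $n,c\ge0$ and all large $k$, the closed set
\[
W_{k,n}=\{F\in M_k:H^0(\ad F(n))\ne0\}
\]
has codimension greater than $c$.
\end{lemma}

\begin{proof}
First let $c=0$. Since $\mathbb O$ spans $\g$, for large $k$ we can choose $k$ pairs $(z_r,\xi_r)$ with distinct $a_r$ such that no nonzero $\phi\in\g\otimes H^0(\OO(n))$ satisfies $[\xi_r,\phi(z_r)]=0$ for all $r$. Let $F_s$ be glued from the $F_{z_r,s\xi_r}$.

If $W_{k,n}=M_k$, then $\ad F_s(n)$ has a nonzero section over $\C(s)$. After multiplication by a power of $s$, it specializes at $s=0$ to a nonzero section $\phi$ of $\g\otimes\OO(n)$ off the $z_r$, which extends over them. Expand the gluing condition \eqref{eq:one} to first order in $s$. It shows that near $z_r$,
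\[
\frac{[\xi_r,\phi]}{(a-a_r)(b-b_r)}
\]
is the difference of a function regular on $a\ne a_r$ and a function regular on $b\ne b_r$. So its double residue $[\xi_r,\phi(z_r)]$ vanishes for every $r$, a contradiction.

Now suppose that $W_{k,n}$ has a component $W$ of codimension at most $c$. By \eqref{eq:flat}, the divisor of a general member of $W$ has at least $k-c$ distinct points, and so at least $k-2c$ simple ones. By factorization, $W$ is dominated by an irreducible subvariety $W'\subset(M_1^{k-2c}\times M_{2c})_{\disj}$ of codimension at most $c$.

Project $W'$ onto the first $i$ factors. The dimension of the image grows by less than $\dim M_1$ for at most $c$ values of $i\le k-2c$, and $W'$ dominates the product of the other factors $M_1$. Hence for a general $F'\in M_{k-3c}$ there is $F''\in M_{3c}$ with $F'\#F''\in W_{k,n}$.

As $M_{3c}$ is of finite type, there is a bound $e=e(c)$ on the order of the poles of local sections of $\ad F''$ in its vertical trivialization. These poles lie on at most $3c$ lines. So a section of $\ad(F'\#F'')(n)$ gives a section of $\ad F'(n+3ce)$. For large $k$ this contradicts the case $c=0$.
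\end{proof}

\begin{proposition}\label{prop:codim}
Let $B_k\subset U_k$ be the set of points lying over pairs $(F,Z)$ for which $F$ is nontrivial on every line through a given point of $\A^2$. The codimension of $B_k$ tends to infinity with $k$.
\end{proposition}

\begin{proof}
The locus where $Z$ has degree $l$ has codimension $l(2h-2)$, so it suffices to treat $B_k\cap M_k$. Fix $n$ distinct lines $\ell_1,\dots,\ell_n$ through the point, with union $C$. If $F\notin W_{k,n}$, then
\[
H^2(\ad F(-1-n))=H^0(\ad F(n-2))^*=0 .
\]
So the first of the maps
\[
T_FM_k=H^1(\ad F(-1))\to H^1(C,\ad F(-1))\to\bigoplus_rH^1(\ell_r,\ad F)
\]
is onto. The second is onto because the underlying map of sheaves on $C$ has cokernel of finite support.

Hence $M_k\to\prod_r\mathrm{Bun}_G(\ell_r)$ is smooth outside $W_{k,n}$. There, nontriviality on all $n$ lines is a condition of codimension $n$. By Lemma~\ref{lem:W}, the set $W_{k,n}$ itself has codimension greater than $n$ for large $k$.
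\end{proof}

\end{document}
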